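# The theory of globally valued fields has a model companion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Globally valued fields are the first-order counterpart of the proper adelic curves of Chen and Moriwaki. We prove the conjecture of Ben Yaacov, Destic, Hrushovski and Szachniewicz that their theory has a model companion, in all characteristics and with Archimedean places allowed. The axioms are effective. It follows that the continuous first-order theory of $\overline{\mathbb Q}$ with the Weil height is model complete and decidable. We also obtain a transfer principle between number fields and function fields.

## 1. Introduction

A *proper adelic curve* [CM] is a field with a measured family of absolute values satisfying the product formula. It determines a height on tuples. A *globally valued field* (GVF) retains only this height. It is a field $K$ with a real function $h$ on nonzero finite tuples, invariant under permutations, such that
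$$h(a)=0\ \ (a\in K^\times),\qquad h(1,1)=0,\qquad h(x\otimes y)=h(x)+h(y),$$
$$h(x)\le h(x,y),\qquad h(x+y)\le h(x,y)+e .$$
Here $e\ge 0$ is fixed. Write $\operatorname{ht}(a)=h(1,a)$. These structures are the models of a theory $\mathrm{GVF}_e$ in unbounded continuous logic [BY, BDHS], in which quantifiers range over elements of bounded height. Every countable GVF comes from a proper adelic curve [BDHS, Cor. 1.3].

A GVF $K$ is *existentially closed in* an extension $L$ if the following holds. Let $\xi$ be a tuple in $L$ satisfying finitely many polynomial equations and inequations over $K$. Let $P_1,\dots,P_q$ be tuples of polynomials over $K$ with $P_j(\xi)\ne0$, and let $\varepsilon>0$. Then some tuple $x$ in $K$ satisfies the same equations and inequations, and $|h(P_j(x))-h(P_j(\xi))|<\varepsilon$ for all $j$. We call $K$ *existentially closed* (e.c.) if this holds for every $L$.

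### Previous results

Ben Yaacov and Hrushovski [BH] proved that $\overline{k(t)}$ with its usual height is e.c., for every field $k$. Szachniewicz [Sz] proved that $\overline{\mathbb Q}$ with the Weil height is e.c. These theorems control formulas with one block of quantifiers; see [CL] for a survey. Destic, Hultberg and Szachniewicz [DHS] proved that heights of varieties vary continuously in families over GVFs. Hultberg [Hu] proved Zhang's inequalities over GVFs and deduced a version that is uniform in families.

To control all formulas one needs to know that the e.c. GVFs form an elementary class. This is Conjecture 12.7 of [BDHS]. To my knowledge it was open for every $e$ and in every characteristic.

### New results

**Theorem A.** For every $e\ge0$, the existentially closed models of $\mathrm{GVF}_e$ form an elementary class. Thus $\mathrm{GVF}_e$ has a model companion.

**Theorem B.**

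1. Two e.c. GVFs are elementarily equivalent if and only if they have the same characteristic and the same value of $\operatorname{ht}(2)$.
2. The theories of $\overline{\mathbb Q}$ and of $\overline{k(t)}$ are model complete and decidable: an algorithm computes the value of a given sentence to any given precision.
3. For every sentence $\varphi$,
$$\lim_{c\to0^+}\varphi(\overline{\mathbb Q},\,c\,h)=\varphi\big(\overline{\mathbb C(t)}\big)=\lim_{p\to\infty}\varphi\big(\overline{\mathbb F_p(t)}\big).$$

Part 1 was anticipated in [BDHS] as a consequence of the conjecture. In contrast with part 2, $\overline{\mathbb Q}$ with its height is undecidable as a classical two-sorted structure [BDHS, §1].

The main estimate also has a consequence that involves no logic. The *essential minimum* $\mu_{\rm ess}(X)$ is the infimum of the $c$ such that the points of height at most $c$ are Zariski dense in $X$.

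**Theorem C.** There is a computable function $D(N,\delta,\varepsilon)$, for rational $0<\varepsilon\le1$, with the following property. Let $X\subset\mathbb P^N_{\overline{\mathbb Q}}$ be irreducible of degree at most $\delta$. Then the points of $X$ of height less than $(1-\varepsilon)\mu_{\rm ess}(X)-\varepsilon$ lie on a hypersurface of degree at most $D(N,\delta,\varepsilon)$ that does not contain $X$.

The bound does not depend on the height of $X$ or on its field of definition.

### Method

The proof has two main steps.

* *Lower bounds for heights can be replaced by upper bounds* (§6). Fix $z$ of large height. If a matrix $A$ sends $y$ to $z$, then $h(y)\ge h(z)-h(A)-O(1)$. In an e.c. field some $A$ makes this nearly an equality.
* *Obstructions to upper bounds occur in bounded degree* (§5). By Hahn–Banach, the only obstruction to generic points of small height is a small section of some $\mathcal O(M)$. We show that a nearly optimal section exists in a degree that depends only on $N$, $\deg X$ and the precision.

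The second step uses the convex bodies attached to filtered linear series by Boucksom–Chen [BC] and Chen–Moriwaki [CM, Ch. 6]. Sections 3 and 4 adapt known ideas, with full proofs. Theorem A does not use the theorems of [BH] and [Sz]; Theorems B and C do.

## 2. Preliminaries

### 2.1 Heights and existential closedness

For a countable GVF $K$, fix a proper adelic curve $(\Omega,\nu)$ with
$$h(x)=\int_\Omega\log\|x\|_v\,d\nu(v),\qquad \|x\|_v=\max_i|x_i|_v .$$
After rescaling $\nu$, the Archimedean absolute values are induced by the usual one on $\mathbb C$. Let $\chi_v$ be $1$ at Archimedean places and $0$ elsewhere. Put
$$\kappa=\int\chi_v\,d\nu=\operatorname{ht}(2)/\log 2 .$$

Any finite set lies in a countable subfield, so height inequalities proved place by place hold in every GVF. In particular one can always take $e=\operatorname{ht}(2)$, so being e.c. does not depend on $e$. We also have
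$$\begin{gathered}
\operatorname{ht}(0)=\operatorname{ht}(1)=0,\qquad 0\le \operatorname{ht}(x_i/x_j)\le h(x)\le\textstyle\sum_i\operatorname{ht}(x_i)\quad(x_j\neq0),\\
\operatorname{ht}(ab),\ \operatorname{ht}(a\pm b)\le \operatorname{ht}(a)+\operatorname{ht}(b)+\operatorname{ht}(2),\\
\operatorname{ht}(\alpha)\le h(1,a_1,\dots,a_n)+\operatorname{ht}(2)\quad\text{if }\alpha^n+a_1\alpha^{n-1}+\dots+a_n=0 .
\end{gathered}\tag{2.1}$$

The height $h(E)$ of a subspace $E\subset K^n$ is the height of its Plücker coordinates. The ultraproduct of GVFs consists of the sequences of bounded height in the ultraproduct of the fields, with the limit height.

**Lemma 2.1.**

(a) Every GVF embeds in an e.c. one.

(b) If $K_0$ is e.c. in $K$ and $K$ is e.c., then $K_0$ is e.c.

(c) Every countable subset of an e.c. GVF lies in a countable e.c. subfield.

(d) An e.c. GVF is algebraically closed and has an element of positive height.

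*Proof.* Part (a) is the usual union of chains argument.

For (b), the hypothesis gives a $K_0$-embedding of $K$ in an ultrapower $K_0^{\mathcal U}$. If $L\supset K_0$, then $L^{\mathcal U}$ contains both $L$ and $K$. So a condition over $K_0$ that is satisfied in $L$ is approximately satisfied in $K$, and hence in $K_0$.

For (c), close the subset under witnesses for conditions with rational bounds, and apply (b).

For (d), we may assume $K$ countable. The adelic structure extends to $\overline K$ [CM, §3.4], so $K=\overline K$. If $\operatorname{ht}$ vanished on $K$, then $K(t)$ with its usual height would be an extension in which $K$ is not e.c. ∎

### 2.2 Mahler measures and Chow forms

Let $K$ be a countable algebraically closed GVF. For each $v$ choose a complete algebraically closed extension $\mathbb C_v$ of $(K,|\cdot|_v)$ with $|\mathbb C_v^\times|=\mathbb R_{>0}$. At Archimedean places we take $\mathbb C_v=\mathbb C$ and send a fixed square root of $-1$ to $i$. The image of $a\in K$ in $\mathbb C$ is then a measurable function of $v$. Put $T_v=\{z\in\mathbb C_v:|z|=1\}$.

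For a nonzero polynomial $P$ over $\mathbb C_v$, let $m_v(P)$ be the logarithm of its Mahler measure if $\chi_v=1$, and of its Gauss norm otherwise. We use these standard facts [BG, §1.6].

* $m_v$ is additive.
* $m_v(P)\ge\log|a|_v$ if $a$ is the leading coefficient of $P$ for some lexicographic order. In particular $m_v(\sum a_jz_j)\ge\log\|a\|_v$.
* If $\Delta(P)$ is the sum of the partial degrees of $P$, then
$$m_v(P)\le\log\max_{z_j\in T_v}|P(z)|\le m_v(P)+\chi_v\,\Delta(P)\log2 .\tag{2.2}$$
* If $\chi_v=0$, finitely many nonzero polynomials attain their Gauss norms simultaneously at some point with coordinates in $T_v$.

For $P$ over $K$ put $m(P)=\int m_v(P)\,d\nu$. The product formula gives $m(P)\ge0$, with equality for constants.

Let $Z\subset\mathbb P^N$ be irreducible of dimension $d$ and degree $\delta$, with affine cone $\widehat Z$. Its *Chow form* $\mathrm{Ch}_Z(u_0,\dots,u_d)$ is the irreducible polynomial that vanishes exactly when the linear forms $u_i$ have a common zero on $Z$. It has degree $\delta$ in each $u_i$ and is symmetric in them up to sign. We use three classical facts. For the first two see [DKS, §1].

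**(C1)** Fix $u_1,\dots,u_d$ over an algebraically closed extension of $K$. Then $\mathrm{Ch}_Z$ is either identically zero in $u_0$, or equal to $\prod_{k=1}^\delta u_0(p_k)$ with $p_k\in\widehat Z\smallsetminus0$.

**(C2)** (Poisson formula.) Let $d\ge1$ and let $s$ be a form of degree $M$ that does not vanish on $Z$. Write the intersection cycle as $\sum n_WW$, so that $\sum n_W\deg W=M\delta$. There is $\gamma\in K^\times$ such that, for $(u_1,\dots,u_d)$ in a dense Zariski open set,
$$\prod_W\mathrm{Ch}_W(u_1,\dots,u_d)^{n_W}=\gamma\prod_ks(p_k).$$

**(C3)** (Mumford [Mu, Prop. 2.11]; see [EF] for this formulation.) Give the coordinates of $\mathbb P^N$ integer weights $w_j\ge0$. Let $S(\rho)$ be the largest total weight of a basis of monomials for the degree $\rho$ part of the coordinate ring of $Z$. Let $w(Z)$ be the largest weight of a monomial occurring in $\mathrm{Ch}_Z$, where the $j$-th coefficient of each $u_i$ has weight $w_j$. Then
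$$\lim_{\rho\to\infty}(d+1)!\,S(\rho)/\rho^{d+1}=w(Z).$$

### 2.3 Small sections

Let $X\subset\mathbb P^N_K$ be irreducible, with ideal $\bigoplus I_n(X)$ and homogeneous coordinate ring $R=\bigoplus R_n$. We say that a nonzero $s\in R_n$ *has level $c$* if there is an integrable function $g$ on $\Omega$ with $\int g\,d\nu\ge c$ and
$$|s(p)|_v\le e^{-g(v)}\|p\|_v^n\qquad\text{for all }v\in\Omega,\ p\in\widehat X(\mathbb C_v).$$
Every nonzero $s$ has some level, nonzero monomials have level $0$, and levels add under products. Put
$$\lambda(X)=\sup\{c/n:\ n\ge1,\ \text{some }s\in R_n\text{ has level }c\}\in[0,\infty].$$

We compare this with a quantity that involves a single degree $n$:
$$\mu_n(X)=\frac1n\sup_{0\ne s\in R_n}\widehat{\deg}(s),\qquad \widehat{\deg}(s)=h(I_n(X))-h(I_n(X)+Ks).$$
Heights of spaces of forms are taken in the monomial basis. This definition and the next lemma make sense without countability, except for the assertion about levels.

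Put $r=\dim R_n$, so that $\log r\le nN$. Fix an isomorphism $\det:\Lambda^rR_n\to K$. For a set $J$ of monomials of degree $n$, write $\mathbf x_J$ for the corresponding tuple in $R_n$. Put
$$\Theta=(\det\mathbf x_J)_{|J|=r},\qquad \phi(s)=(\det(s,\mathbf x_J))_{|J|=r-1}.$$
The linear map $\phi$ is injective. Up to signs, $\Theta$ and $\phi(s)$ are Plücker coordinates of $I_n(X)$ and $I_n(X)+Ks$. Hence
$$\widehat{\deg}(s)=h(\Theta)-h(\phi(s)).$$
Taking a monomial for $s$ shows that $\mu_n(X)\ge0$.

**Lemma 2.2.** A nonzero $s\in R_n$ has level $\widehat{\deg}(s)-\kappa\log r$. If $L$ is a GVF extension of $K$ and $p\in X(L)$ satisfies $s(p)\ne0$, then
$$h(p)\ge\widehat{\deg}(s)/n-\kappa N .$$

*Proof.* At a place $v$, choose $J$ with $|\det\mathbf x_J|_v=\|\Theta\|_v$. Expanding $s$ in the basis $\mathbf x_J$ by Cramer's rule gives
$$|s(p)|_v\le r^{\chi_v}\,\|\phi(s)\|_v\,\|\Theta\|_v^{-1}\,\|p\|_v^n .$$
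This proves the first assertion. For the second, integrate the logarithm of the same inequality over the places of a countable subfield of $L$ containing the data. ∎

## 3. Duality

Let $K$ be a countable algebraically closed GVF, and let $X\subset\mathbb P^{N_1}\times\dots\times\mathbb P^{N_q}$ be irreducible. Put $N+1=\prod(N_j+1)$. For $b\in\mathbb Z_{>0}^q$ define the finite morphism
$$\theta_b(x^{(1)},\dots,x^{(q)})=(x^{(1)})^{b_1}\otimes\dots\otimes(x^{(q)})^{b_q}\in\mathbb P^N ,$$
where powers are taken coordinatewise. Put $X_b=\theta_b(X)$. Then $h(\theta_bx)=\sum b_jh(x^{(j)})$.

The next proposition is in the spirit of [Ba] and [Sz], which treat $\overline{\mathbb Q}$.

**Proposition 3.1.** Let $c\in\mathbb R^q$. Suppose that for every $a\in\mathbb Q_{>0}^q$ there are $\rho\in\mathbb Q_{>0}$ and $b\in\mathbb Z_{>0}^q$ with
$$\rho a_j\le b_j\ \text{ for all }j,\qquad \lambda(X_b)\le\rho\,a\cdot c .$$
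Then $L=K(X)$ has a GVF structure extending that of $K$ for which the generic point $x$ satisfies $h(x^{(j)})\le c_j$ for all $j$.

*Proof.* For a nonzero tuple $f$ in $L$, let $[f]$ be the function $w\mapsto\log\|f\|_w$ on the set of all absolute values of $L$. Let $V_L$ be the $\mathbb Q$-span of these functions. Let $\mathcal P$ be the span of the $[f]$ with $f\in L^\times$. Define $V_K$ in the same way as $V_L$. An element $E\in V_K$ pulls back to $V_L$, and has an integral $\int E$ over $\Omega$.

Scale each $x^{(j)}$ so that one coordinate is $1$. Put $D_j=[x^{(j)}]\ge0$ and $D_a=\sum a_jD_j$.

*Claim.* If $b\in\mathbb Z_{>0}^q$ and $D_b\ge E+P$ with $E\in V_K$ and $P\in\mathcal P$, then $\int E\le\lambda(X_b)$.

Put $y=\theta_b(x)$ and number its coordinates so that $y_0=1$. Clear denominators and take the norm from $L$ to $K(X_b)$. This gives $M\ge1$ and $f\in K(X_b)^\times$ with
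$$\log|f|_w\le M\log\|y\|_w-ME(w)\tag{3.1}$$
for every absolute value $w$ of $K(X_b)$.

For divisorial $w$ trivial on $K$ we have $E(w)=0$. So (3.1) says that $\sigma=fY_0^M$ is a section of $\mathcal O(M)$ on the normalization of $X_b$, where $Y_0$ is the zeroth homogeneous coordinate. The section ring of the normalization is finite over the coordinate ring $R$ of $X_b$ and has the same fraction field. Hence there is a nonzero homogeneous $G\in R$ with $G\sigma^k\in R$ for all $k\ge1$.

A point $p\in X_b(\mathbb C_v)$ that lies on no proper $K$-subvariety gives an absolute value on $K(X_b)$ extending $v$. At such a point, (3.1) gives $|\sigma(p)|_v\le e^{-ME(v)}\|p\|_v^M$. Since $K$ is countable, these points are dense in $X_b(\mathbb C_v)$ by Baire's theorem. By continuity, if $G$ has level $c_G$, then $G\sigma^k$ has level $c_G+kM\int E$. Letting $k\to\infty$ proves the claim.

For $D\in V_L$ define
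$$\pi(D)=\inf\Big\{a\cdot c+\int E:\ D\le D_a+E+P,\ \ a\in\mathbb Q^q_{>0},\ E\in V_K,\ P\in\mathcal P\Big\}.$$
This set is nonempty. Indeed, write the entries of a tuple $f$ as $F_i(x)/F(x)$, with forms of a common multidegree $a$. Let $\gamma$ be the tuple of all coefficients of the $F_i$. Then
$$[f]\le D_a+[\gamma]+k\,[(1,2)]-[F(x)]$$
for some integer $k$. Also $-[f]\le-[f_i]$ for any nonzero entry $f_i$.

The function $\pi$ is subadditive and positively $\mathbb Q$-homogeneous. Suppose that $0\le D_a+E+P$, and choose $\rho,b$ as in the hypothesis. Then $D_b\ge\rho D_a\ge-\rho E-\rho P$. The claim gives $-\rho\int E\le\rho\,a\cdot c$. Thus $\pi(0)\ge0$, and so $\pi$ is finite everywhere.

By Hahn–Banach there is a $\mathbb Q$-linear map $\ell:V_L\to\mathbb R$ with $\ell\le\pi$. Letting $a$ tend to $0$ in the definition of $\pi$, we see that:

* $\ell$ is nonnegative on nonnegative functions;
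* $\ell$ vanishes on $\mathcal P$;
* $\ell(E)=\int E$ for $E\in V_K$.

Letting $a$ tend to the $j$-th unit vector gives $\ell(D_j)\le c_j$.

Put $h(f)=\ell([f])$. The triangle inequality follows from $[f+f']\le[(f,f')]+[(1,2)]$. The other axioms are immediate. ∎

**Corollary 3.2.** If $K$ is countable and e.c., and $X\subset\mathbb P^N_K$ is irreducible, then the essential minimum of $X(K)$ equals $\lambda(X)$.

*Proof.* If $s\in R_n$ has level $c$, the product formula gives $h(p)\ge c/n$ whenever $s(p)\ne0$. So $\mu_{\rm ess}\ge\lambda$. If $\lambda(X)<\infty$, apply Proposition 3.1 with $q=1$, $c=\lambda(X)$, $b=1$ and $\rho=1/a$. Existential closedness then gives $\mu_{\rm ess}\le\lambda$. ∎

## 4. Siegel's lemma

Over $\overline{\mathbb Q}$ the next statement is the absolute Siegel lemma of Roy–Thunder and Zhang [RT, Zh]. That e.c. GVFs have properties of this kind is noted in [BDHS, §1]; see also [Hu]. We need an error term that is independent of the ambient dimension.

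**Proposition 4.1.** Let $K$ be e.c., let $E\subset K^n$ have dimension $r\ge1$, and let $\eta>0$. Then $E$ has a basis $s_1,\dots,s_r$ with
$$\sum h(s_i)\le h(E)+2\kappa r\log r+\eta .$$

*Proof.* By Lemma 2.1 we may assume $K$ countable. For each $v$, let $J(v)$ be the first set of $r$ indices at which the Plücker coordinate of $E$ has maximal absolute value. The coordinates indexed by $J(v)$ form a basis of the dual of $E$. By Cramer's rule,
$$\|p\|_v\le r^{\chi_v}\max_{j\in J(v)}|p_j|_v\qquad(p\in E\otimes\mathbb C_v).\tag{4.1}$$
For irreducible $Z\subset\mathbb P(E)$, let $\mathrm{Ch}_Z^v$ be its Chow form written in this basis. Put
$$H(Z)=\frac1{\deg Z}\int m_v(\mathrm{Ch}^v_Z)\,d\nu .$$
The integral exists because $J(v)$ is measurable and takes finitely many values.

We prove by induction on $d=\dim Z$ that, for every $\eta>0$, there are linearly independent points $p_0,\dots,p_d\in Z(K)$ with
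$$\sum h(p_i)\le H(Z)+(d+1)\kappa\log r+\eta.\tag{4.2}$$
For $d=0$ this follows from (4.1).

Let $d\ge1$, and let $s$ be a form of degree $M$ that has level $c$ on $Z$, with function $g$. In the notation of (C1) and (C2), inequality (4.1) gives
$$\log|s(p_k)|_v\le-g(v)+M\chi_v\log r+M\,m_v\big(u_0\mapsto u_0(p_k)\big).$$
Sum over $k$. If $\chi_v=1$, average over the $u_1,\dots,u_d$ with coefficients in $T_v$. If $\chi_v=0$, choose such $u_i$ at which (C2) holds and the $\mathrm{Ch}_W^v$ attain their Gauss norms. In both cases
$$\sum_W n_W\,m_v(\mathrm{Ch}^v_W)\le\log|\gamma|_v+M\,m_v(\mathrm{Ch}^v_Z)+\deg Z\,\big(M\chi_v\log r-g(v)\big).$$
Integrate and divide by $M\deg Z$. It follows that some component $W$ satisfies
$$H(W)\le H(Z)-c/M+\kappa\log r .$$

By induction $H(W)\ge-d\kappa\log r$, so $\lambda(Z)<\infty$. Choose $s$ with $c/M$ close to $\lambda(Z)$, and choose $p_0,\dots,p_{d-1}\in W$ by induction. Their linear span does not contain $Z$. By Corollary 3.2 there is a point $p_d\in Z(K)$ outside this span whose height exceeds $\lambda(Z)$ by as little as we wish. This proves (4.2).

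Finally take $Z=\mathbb P(E)$. Then $\mathrm{Ch}^v_Z$ is the $J(v)$-th Plücker coordinate times the generic $r\times r$ determinant. So $H(Z)\le h(E)+\kappa\log r!$, and (4.2) gives the result. ∎

## 5. The essential minimum is detected in bounded degree

**Theorem 5.1.** There are computable functions $n_0(N,\delta,\varepsilon)$ and $C(N,\varepsilon)$, for rational $0<\varepsilon\le1$, with the following property. Let $K$ be a countable e.c. GVF, and let $X\subset\mathbb P^N_K$ be irreducible of degree at most $\delta$. Then for all $n\ge n_0(N,\delta,\varepsilon)$,
$$\lambda(X)\le(1+\varepsilon)\,\mu_n(X)+C(N,\varepsilon)\,\kappa .$$

It is essential that $C$ does not depend on $\delta$. This lets us remove the Archimedean error later by raising coordinates to a high power.

If $X$ is a point $p$, then $\lambda(X)=h(p)=\mu_n(X)$. So assume $d=\dim X\ge1$. We may also assume $\delta=\deg X$.

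Choose a smooth point of $X(K)$. Choose linear forms $y_0,\dots,y_d$ such that $y_0$ does not vanish there and the $y_i/y_0$ are local parameters. For $0\ne s\in R_n$, let $\operatorname{val}(s)\in\mathbb N^d$ be the least exponent, in the graded lexicographic order, in the expansion of $s/y_0^n$. Then:

* $\operatorname{val}$ is additive on products;
* elements with distinct values are linearly independent, and a subspace $V\subset R_n$ has exactly $\dim V$ values;
* $\operatorname{val}(s)\in[0,n\delta]^d$, because the order of vanishing of $s$ is at most the degree $n\delta$ of its divisor.

Let $F^cR_n$ be the $K$-span of the elements of level $c$. Then $F^0R_n=R_n$ and $F^cR_n\cdot F^{c'}R_{n'}\subset F^{c+c'}R_{n+n'}$.

### 5.1 Small sections force the height of $X$ to be large

**Lemma 5.2.** Let $0\ne\sigma_i\in F^{n_ic_i}R_{n_i}$ for $i=1,\dots,k$, with $n_i\ge1$ and $c_i\ge0$. Let $\Sigma\subset\mathbb R^{d+1}$ be the convex hull of the points $(\operatorname{val}(\sigma_i)/n_i,0)$ and $(\operatorname{val}(\sigma_i)/n_i,c_i)$. Then
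$$(d+1)!\operatorname{vol}\Sigma\le m(\mathrm{Ch}_X)+\kappa\delta(N+1)^2 .$$

*Proof.* Decreasing the $c_i$ slightly, we may assume them rational. Let $M$ be a common multiple of the $n_i$ such that all $Mc_i$ are integers. Put $\tau_i=\sigma_i^{M/n_i}\in F^{Mc_i}R_M$.

Form a list $t_0,\dots,t_l$ in $R_M$, with weights $w_j$, as follows. Take the nonzero monomials, with weight $0$. For each $i$, add a basis of $F^{Mc_i}R_M$ made of elements of level $Mc_i$, with weight $Mc_i$. Thus $t_j$ has level $w_j$, with some function $g_j$, and $l+1\le(k+1)\binom{M+N}N$. The $t_j$ embed $X$ as a variety $X'\subset\mathbb P^l$ of degree $\delta M^d$. We estimate the weight $w(X')$ of (C3) from both sides.

*Upper bound.* Let $\mathcal R(f_0,\dots,f_d)$, for $f_i\in R_M$, be the Chow form of the $M$-th Veronese image of $X$. Comparing zero sets and degrees, we can normalize it so that
$$\mathcal R(u_0^M,\dots,u_d^M)=\mathrm{Ch}_X(u_0,\dots,u_d)^{M^{d+1}} .$$

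Let $f_0,\dots,f_d\in R_M\otimes\mathbb C_v$ satisfy $|f_i(p)|_v\le\|p\|_v^M$ on $\widehat X(\mathbb C_v)$. We claim that
$$\log|\mathcal R(f_0,\dots,f_d)|_v\le M^{d+1}\big(m_v(\mathrm{Ch}_X)+\chi_v\delta(N+1)^2\big).\tag{5.1}$$
We may assume that $\mathcal R(f_0,\dots,f_d)\ne0$. By (C1), as a function of $f_0$, the form $\mathcal R$ is a product of evaluations at points $p_k\in\widehat X(\mathbb C_v)$. By §2.2 there is a linear form $u_0$ with coefficients in $T_v$ such that $\prod|u_0(p_k)|_v\ge\prod\|p_k\|_v$. So replacing $f_0$ by $u_0^M$ does not decrease $|\mathcal R|_v$. Repeat this for $f_1,\dots,f_d$ and apply (2.2). This proves (5.1).

We have $\mathrm{Ch}_{X'}(z)=\mathcal R(\sum_jz_{0j}t_j,\dots,\sum_jz_{dj}t_j)$. The bound (5.1) applies on the polydisc $|z_{ij}|_v\le e^{g_j(v)}(l+1)^{-\chi_v}$. Take a monomial of $\mathrm{Ch}_{X'}$ of weight $w(X')$. Let $\gamma\in K^\times$ be its coefficient and $a_j$ its total degree in $z_{0j},\dots,z_{dj}$. By Cauchy's inequality,
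$$\log|\gamma|_v+\sum_ja_j\big(g_j(v)-\chi_v\log(l+1)\big)$$
is at most the right side of (5.1). Since $\sum a_j=(d+1)\delta M^d$, integration gives
$$w(X')\le M^{d+1}\big(m(\mathrm{Ch}_X)+\kappa\delta(N+1)^2\big)+\kappa(d+1)\delta M^d\log(l+1).\tag{5.2}$$

*Lower bound.* Let $\Pi$ be the convex hull of the $\operatorname{val}(\tau_i)$. Then $M\Sigma$ is the region under the graph of a concave piecewise linear function $G\ge0$ on $\Pi$.

Let $\rho\ge1$ and $\alpha\in\rho\Pi\cap\mathbb Z^d$. Write $\alpha=\sum b_i\operatorname{val}(\tau_i)$ with real $b_i\ge0$ such that $\sum b_i=\rho$ and $\sum b_iMc_i=\rho\,G(\alpha/\rho)$. The vector $\beta=\alpha-\sum\lfloor b_i\rfloor\operatorname{val}(\tau_i)$ lies in $\mathbb N^d$. The sum of its entries is bounded by an integer $A$ that is independent of $\rho$ and $\alpha$.

Multiply $y_1^{\beta_1}\cdots y_d^{\beta_d}\prod_i\tau_i^{\lfloor b_i\rfloor}$ by a power of $y_0$ to obtain an element of $R_{(\rho+A)M}$. This element has value $\alpha$. It is a linear combination of monomials of degree $\rho+A$ in the $t_j$, each of weight at least $\rho\,G(\alpha/\rho)-\sum_iMc_i$.

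These elements are linearly independent as $\alpha$ varies. Now $S(\rho+A)$ is the sum, over integers $w\ge1$, of the dimension of the span of the monomials of weight at least $w$. Hence, as $\rho\to\infty$,
$$S(\rho+A)\ge\sum_\alpha\Big(\rho\,G(\alpha/\rho)-\sum_iMc_i\Big)=\rho^{d+1}\big(M^{d+1}\operatorname{vol}\Sigma+o(1)\big).$$
By (C3), $w(X')\ge(d+1)!\,M^{d+1}\operatorname{vol}\Sigma$. Compare this with (5.2), divide by $M^{d+1}$, and let $M\to\infty$. ∎

### 5.2 A uniform lower bound for the height of $I_n(X)$

In the rest of this section, the constants implied by $O(\cdot)$ are computable from $N$ and $\delta$ alone. Over number fields, bounds of the following type go back to David and Philippon [DP].

**Lemma 5.3.** For $n\ge\delta$ we have $r=\dim R_n=\delta n^d/d!+O(n^{d-1})$. Moreover there is an integer $\omega_n=n^{d+1}/(d+1)!+O(n^d)$ such that
$$h(I_n(X))\ge\omega_n\,m(\mathrm{Ch}_X)-\kappa Nnr .$$

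*Proof.* Let $u_0,\dots,u_d$ be linear forms with indeterminate coefficients, and let $F=K(u)$. They define a finite morphism $X_F\to\mathbb P^d_F$ of degree $\delta$. Let $F'$ be the function field of $\mathbb P^d_F$.

The $F'$-span of the $x^\beta/u_0(x)^k$ with $|\beta|=k$ increases strictly with $k$ until it equals $F(X)$. So there are monomials $x^{\beta_1},\dots,x^{\beta_\delta}$ of degree $\delta-1$ that give a basis of $F(X)$ over $F'$. Put $n'=n-\delta+1$. The products
$$u_0(x)^{\alpha_0}\cdots u_d(x)^{\alpha_d}\,x^{\beta_i}\qquad(|\alpha|=n',\ 1\le i\le\delta)\tag{5.3}$$
are then linearly independent in $R_n\otimes F$. There are $r'=\delta\binom{n'+d}d$ of them. Chardin's bound [Ch] gives $r\le\delta\binom{n+d}d$. This proves the estimate for $r$, and shows that $r-r'=O(n^{d-1})$.

Complete (5.3) to a basis with $r-r'$ monomials. Let $\Phi(u)\in K[u]\smallsetminus0$ be the determinant of this basis. If the coefficients of the $u_i$ lie in $T_v$, multilinearity gives $|\Phi(u)|_v\le(N+1)^{nr\chi_v}\|\Theta\|_v$. Therefore
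$$m(\Phi)\le h(I_n(X))+\kappa Nnr .$$
Since $m$ is additive and nonnegative, it remains to show that $\mathrm{Ch}_X$ divides $\Phi$ to order at least
$$\omega_n:=\binom{n'+d}{d+1}-n(r-r').$$

The order in question is the multiplicity of $\Phi$ at a general point $u^0$ of the hypersurface $\mathrm{Ch}_X=0$. This hypersurface is the image of the irreducible incidence variety $\{(p,u):p\in X,\ u_i(p)=0\text{ for all }i\}$. So we may assume that the $u_i^0$ all vanish at a smooth point $p$ of $X$.

Choose a basis $f_1,\dots,f_r$ of $R_n$ adapted to the filtration by order of vanishing at $p$. Let $o_i$ be the order of $f_i$. Forms of degree $n$ realize all $n$-jets at $p$. So for $k\le n$, exactly $\binom{k+d}d$ of the $o_i$ are at most $k$. It follows that
$$\sum_i\max(n'-o_i,0)=\sum_{k=0}^{n'-1}\binom{k+d}d=\binom{n'+d}{d+1}.$$

Substitute $u=u^0+w$ in (5.3). The coefficient of a monomial of degree $k$ in $w$ is an element of $R_n$ that vanishes at $p$ to order at least $n'-k$. So the $f_i$-coordinate of each product (5.3) vanishes at $w=0$ to order at least $n'-o_i$.

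In each term of the expansion of the determinant, all but $r-r'$ of the $f_i$ are paired with a product (5.3). Hence each term vanishes at $w=0$ to order at least $\omega_n$. ∎

### 5.3 Proof of Theorem 5.1

Write $\mu=\mu_n(X)$ and fix $\eta>0$. The idea is that the sections of degree $n$ already account for almost all the volume allowed by Lemma 5.2. A much smaller section of any degree would add too much volume.

*Step 1: a good basis of $R_n$.* We have
$$h(\phi(R_n))\le(r-1)h(\Theta)+\kappa r\log r .$$
To see this, compute the Plücker coordinates of $\phi(R_n)$ from a basis of $R_n$ of determinant $1$. At a place $v$, change to a monomial basis $\mathbf x_J$ with $|\det\mathbf x_J|_v=\|\Theta\|_v$. The image of a monomial under $\phi$ has norm at most $\|\Theta\|_v$. So the Plücker coordinates have absolute value at most $(r!)^{\chi_v}\|\Theta\|_v^{r-1}$.

Proposition 4.1, applied to $\phi(R_n)$, now gives a basis $s_1,\dots,s_r$ of $R_n$ with
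$$\sum\widehat{\deg}(s_i)\ge h(I_n(X))-3\kappa r\log r-\eta .$$
By Lemma 2.2, $s_i$ has level $l_i=\widehat{\deg}(s_i)-\kappa\log r\le n\mu$. Put $\Lambda=\sum\max(l_i,0)$. Lemma 5.3 and $\log r\le nN$ give
$$\omega_n\,m(\mathrm{Ch}_X)\le\Lambda+5\kappa Nnr+\eta,\qquad \Lambda\le nr\mu .$$
For $n$ beyond a computable bound we have $r\le2\delta n^d$ and $\omega_n\ge n^{d+1}/(2(d+1)!)$. Then
$$\frac{m(\mathrm{Ch}_X)}{(d+1)!}\le\frac{\Lambda}{n^{d+1}}+O\Big(\frac\mu n\Big)+20\kappa N\delta+2\eta.\tag{5.4}$$

*Step 2: the convex bodies in degree $n$.* Put $V^0=R_n$. For $c>0$, let $V^c\subset F^{nc}R_n$ be the span of the $s_i$ with $l_i\ge nc$. Let $\Pi^c$ be the convex hull of $\frac1n\operatorname{val}(V^c\smallsetminus0)$.

A convex set $\Pi\subset[0,B]^d$ contains at most
$$\operatorname{vol}(\Pi+[0,1]^d)\le\operatorname{vol}\Pi+d(B+1)^{d-1}$$
lattice points. The inequality follows by adding the $d$ unit segments one at a time. Taking $B=n\delta$, we get
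$$\operatorname{vol}\Pi^c\ge n^{-d}\dim V^c-O(1/n).$$
Hence, for $n$ beyond a computable bound,
$$\int_0^\mu\operatorname{vol}\Pi^c\,dc\ge\frac\Lambda{n^{d+1}}-O\Big(\frac\mu n\Big),\qquad\operatorname{vol}\Pi^0\ge\frac\delta{2\,d!}.\tag{5.5}$$

*Step 3: adding one section.* Suppose that $(1+\varepsilon)\mu<t<\lambda(X)$. Choose $M$ and $\sigma\in R_M$ of level $Mt$. Apply Lemma 5.2 to $\sigma$ together with elements realizing all the values on $V^c$, for $c=0$ and for each positive $c=l_i/n$.

The resulting body $\Sigma$ contains $\Pi^c\times\{c\}$ for $0\le c\le\mu$. It also contains the cone with base $\Pi^0\times\{0\}$ and apex $(\operatorname{val}(\sigma)/M,t)$. Count the slices up to height $\mu$, and the part of the cone above height $\mu$. By (5.5),
$$\operatorname{vol}\Sigma\ge\frac\Lambda{n^{d+1}}-O\Big(\frac\mu n\Big)+\frac{\delta\,t\,(1-\mu/t)^{d+1}}{2\,(d+1)!}.$$

Combine this with Lemma 5.2 and (5.4). The term $\Lambda$ cancels. Let $\eta\to0$, divide by $\delta$, and use $\mu<t$. We obtain
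$$t\,(1-\mu/t)^{d+1}\le C_1\frac tn+C_0\,\kappa .$$
Here $C_1=C_1(N,\delta)$ is computable, and $C_0=2(N+1)!\,(20N+(N+1)^2)$.

We have $1-\mu/t\ge\varepsilon/2$. So if also $n\ge2C_1(2/\varepsilon)^{N+1}$, then $t\le2C_0(2/\varepsilon)^{N+1}\kappa$. The theorem follows, with $C(N,\varepsilon)=2C_0(2/\varepsilon)^{N+1}$. ∎

### 5.4 Proof of Theorem C

By [Sz], $\overline{\mathbb Q}$ is e.c., and $\kappa=1$. Choose an integer $k\ge(C(N,\varepsilon)+N+1)/\varepsilon$. The variety $X_k=\theta_k(X)$ has degree at most $k^N\delta$ and essential minimum $k\,\mu_{\rm ess}(X)$.

Put $n=n_0(N,k^N\delta,\varepsilon)$. Corollary 3.2 and Theorem 5.1 give
$$\mu_n(X_k)\ge(1-\varepsilon)\,k\,\mu_{\rm ess}(X)-C(N,\varepsilon).$$
Choose a form $s$ of degree $n$, nonzero on $X_k$, with $\widehat{\deg}(s)\ge n(\mu_n(X_k)-1)$. By Lemma 2.2, every $x\in X(\overline{\mathbb Q})$ with $s(\theta_kx)\ne0$ has $h(x)\ge(1-\varepsilon)\mu_{\rm ess}(X)-\varepsilon$. Take $D=kn$. ∎

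## 6. Upper bounds for heights suffice

Let $y$ be a vector of length $k$ and $z$ a nonzero vector of length $2$. If a $2\times k$ matrix $A$ sends $y$ to a nonzero multiple of $z$, then in any GVF
$$h(y)\ge h(z)-h(A)-\kappa\log k.\tag{6.1}$$
In an e.c. field this bound can be made sharp up to a constant.

**Lemma 6.1.** Let $L$ be e.c., and let $y\in L^k$ and $z\in L^2$ be nonzero with $h(z)\ge3h(y)$. Then there is a matrix $A$ over $L$ with $Ay\in L^\times z$ and
$$h(A)\le h(z)-h(y)+C_k ,$$
where $C_k$ depends only on $k$ and $\kappa$.

*Proof.* Consider the subspaces
$$W=\{A:Ay\in Lz\}\ \supset\ W_0=\{A:Ay=0\}$$
of $L^{2k}$, of dimensions $2k-1$ and $2k-2$. The hyperplane $W$ has equation $(z_2,-z_1)\otimes y$, so $h(W)=h(z)+h(y)$. We have $W_0=y^\perp\oplus y^\perp$, so $h(W_0)=2h(y)$.

By Proposition 4.1, $W$ has a basis whose heights sum to at most $h(z)+h(y)+C'$, where $C'$ depends only on $k$ and $\kappa$. At least one basis vector lies outside $W_0$.

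Suppose that exactly one does, say $A$. The others form a basis of $W_0$, so their heights sum to at least $2h(y)-\kappa\log(2k-2)!$. Then $A$ satisfies the required bound.

Suppose that at least two do. Since heights are nonnegative, one of them has height at most
$$\tfrac12\big(h(z)+h(y)+C'\big)\le h(z)-h(y)+\tfrac12C'.\qquad∎$$

**Proposition 6.2.** Let $K$ be an algebraically closed GVF with an element of positive height. Suppose that $K$ has the following property.

> **(U)** Let $X\subset\prod_{j=1}^q\mathbb P^{N_j}$ be irreducible over $K$, and let $c\in\mathbb Q_{\ge0}^q$. Suppose that some GVF extension of $K$ contains a point $\xi$ of $X$, generic over $K$, with $h(\xi^{(j)})\le c_j$ for all $j$. Then for every $\varepsilon>0$, the points $x\in X(K)$ with $h(x^{(j)})\le c_j+\varepsilon$ for all $j$ are Zariski dense.

Then $K$ is e.c.

*Proof.* Let $L$, $\xi$, $P_j$ and $\varepsilon$ be as in the definition of existential closedness. We may enlarge $L$ so that it is e.c. Repeating entries if necessary, we may assume that all the $P_j$ have the same length $k\ge2$. Put $y_j=P_j(\xi)$.

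Choose an integer $M>(C_k+1+\kappa\log k)/\varepsilon$. Choose $z\in K^2$ with $h(z)\ge3M\max_jh(y_j)$. Lemma 6.1, applied to the coordinatewise powers $y_j^M$, gives matrices $A_j$ over $L$ with
$$A_jy_j^M\in L^\times z,\qquad h(A_j)\le h(z)-Mh(y_j)+C_k .$$

Let $X$ be the Zariski closure over $K$ of the point $\big((1:\xi),([y_j])_j,([A_j])_j\big)$ in a product of projective spaces. On a nonempty open subset of $X$, every $K$-point has the form $\big((1:x),([P_j(x)])_j,([B_j])_j\big)$, where $x$ satisfies the prescribed equations and inequations, and $B_jP_j(x)^M\in K^\times z$. This is because these conditions are constructible over $K$ and hold at the generic point.

By (U) there is such a point with
$$h(P_j(x))<h(y_j)+\varepsilon,\qquad h(B_j)\le h(A_j)+1 .$$
Then (6.1) gives
$$M\,h(P_j(x))\ge h(z)-h(B_j)-\kappa\log k>M\,h(y_j)-M\varepsilon .$$
So $|h(P_j(x))-h(y_j)|<\varepsilon$ for all $j$. ∎

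## 7. The axioms

### 7.1 A dichotomy of bounded complexity

**Proposition 7.1.** Given integers $N_1,\dots,N_q,\delta,B$, a vector $c\in\mathbb Q^q_{\ge0}$ and a rational $\varepsilon>0$, one can compute integers $Q$ and $n$ with the following property. Let $K$ be e.c. with $\kappa\le B$. Let $X\subset\prod\mathbb P^{N_j}$ be irreducible, of degree at most $\delta$ in the Segre embedding into $\mathbb P^N$. Then at least one of the following holds.

(i) The points $x\in X(K)$ with $h(x^{(j)})\le c_j+\varepsilon$ for all $j$ are Zariski dense.

(ii) There are $b\in\{1,\dots,Q\}^q$ and a form $s\notin I_n(X_b)$ of degree $n$ with
$$h(I_n(X_b))-h(I_n(X_b)+Ks)\ge n\,(b\cdot c+BN+1).$$

*Proof.* Put $|c|=\sum c_j$. Choose a rational $0<\varepsilon'\le1$ with $\varepsilon'|c|\le\varepsilon/4$. Then choose $Q$ with
$$2(|c|+BN+1)+C(N,\varepsilon')\,B\le Q\varepsilon/4,$$
and put $n=n_0(N,Q^N\delta,\varepsilon')$.

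Both alternatives persist under extension of the base field. So by Lemma 2.1 we may assume $K$ countable. Suppose that (ii) fails.

Let $a\in\mathbb Q^q_{>0}$, scaled so that $\sum a_j=1$. Put $b_j=\lceil Qa_j\rceil\in\{1,\dots,Q\}$. Then $\deg X_b\le Q^N\delta$ and $b\cdot c\le Q\,a\cdot c+|c|$. Theorem 5.1 gives
$$\lambda(X_b)\le(1+\varepsilon')(b\cdot c+BN+1)+C(N,\varepsilon')B\le Q\,(a\cdot c+\varepsilon/2).$$
So Proposition 3.1 applies to the vector $(c_j+\varepsilon/2)_j$. Since $K$ is e.c. in the resulting GVF $K(X)$, alternative (i) holds. ∎

### 7.2 An auxiliary classical theory

Consider classical two-sorted structures $\mathfrak M=(F,\Gamma,h)$. Here $F$ is a field, $\Gamma$ is an ordered $\mathbb Q$-vector space with a constant $1>0$, and $h$ is a family of maps $F^k\to\Gamma$. We set $h=0$ on zero tuples. For a positive integer $B$, let $T_B$ consist of the following axioms.

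1. $F$ is algebraically closed. The height axioms hold with $e=\operatorname{ht}(2)$, and so do the inequalities (2.1). We have $2\operatorname{ht}(2)\le B$, and $\operatorname{ht}(a)\ge1$ for some $a$.
2. For all $N_1,\dots,N_q,c,\varepsilon$ and $D\ge2$, take $Q,n$ from Proposition 7.1 with $\delta=D^N$. Suppose that an irreducible $X\subset\prod\mathbb P^{N_j}\subset\mathbb P^N$ is cut out by forms of degree $D$, and that a form $g$ of degree $D$ does not vanish on $X$. Then either (ii) holds, or there is $x\in X(F)$ with $g(x)\ne0$ and $h(x^{(j)})\le c_j+\varepsilon$ for all $j$.

Each instance of axiom 2 is a first-order sentence that can be written down effectively. Indeed, by Bézout's inequality the degrees of the components of the zero set sum to at most $\delta$. So a nonempty zero set $X$ is irreducible exactly when no product of two forms of degree $\delta$ vanishes on $X$ unless one factor does. Also $I_n(X_b)$ is the space of forms of degree $n$ vanishing on $\theta_b(X(F))$.

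Thus $T_B$ is recursively axiomatized. By Lemma 2.1 and Proposition 7.1, every e.c. GVF with $2\operatorname{ht}(2)\le B$ is a model of $T_B$, with $\Gamma=\mathbb R$.

Call an element of $\Gamma$ *finite* if its absolute value is bounded by an integer. Such an element has a real standard part $\operatorname{st}$. For a model $\mathfrak M$ of $T_B$, let $\mathfrak M^{\rm fin}$ be the set of $a\in F$ of finite height, with the height function $\operatorname{st}\circ h$.

**Proposition 7.2.** For every model $\mathfrak M$ of $T_B$, the structure $K=\mathfrak M^{\rm fin}$ is an e.c. GVF.

*Proof.* By axiom 1, $K$ is an algebraically closed GVF with $\kappa\le B$ and with an element of positive height. By (2.1), a projective point over $F$ has finite height if and only if it is defined over $K$. The same then holds for linear subspaces.

By Proposition 6.2 it suffices to check (U). Let $X,c,\xi,\varepsilon$ be as in (U), with $\varepsilon$ rational. Given a nonempty open subset of $X$, choose $D$ and $g$ over $K$ as in axiom 2, such that $g\ne0$ defines a smaller open subset. The variety $X_F$ is irreducible, so axiom 2 applies to it.

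Suppose that (ii) holds in $\mathfrak M$. The space $I_n(X_b)$ is defined over $K$, so it has finite height. By (ii), the space $I_n(X_b)+Fs$ also has finite height, so it is defined over $K$. We may therefore take $s$ over $K$. Taking standard parts gives
$$\widehat{\deg}(s)\ge n(b\cdot c+BN+1)$$
in $K$. Since $\xi$ is generic over $K$, we have $s(\theta_b\xi)\ne0$. Lemma 2.2 now gives
$$b\cdot c\ge h(\theta_b\xi)\ge b\cdot c+1,$$
a contradiction.

So there is $x\in X(F)$ with $g(x)\ne0$ and $h(x^{(j)})\le c_j+\varepsilon$ for all $j$. These heights are finite, so $x\in X(K)$. This proves (U). ∎

### 7.3 Proof of Theorem A

Let $K_i$ be e.c. models of $\mathrm{GVF}_e$, and choose a positive integer $B\ge2e$. The classical ultraproduct $\mathfrak M$ of the structures $(K_i,\mathbb R,h)$ is a model of $T_B$. The GVF ultraproduct of the $K_i$ is $\mathfrak M^{\rm fin}$, which is e.c. by Proposition 7.2. So the e.c. models are closed under ultraproducts.

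Let $T^*$ be their common continuous theory. By compactness, any model of $T^*$ embeds elementarily in an ultraproduct of e.c. models. It is therefore e.c., by Lemma 2.1(b). So the models of $T^*$ are exactly the e.c. models of $\mathrm{GVF}_e$.

Every embedding between models of $T^*$ is thus existential, and Robinson's test shows that $T^*$ is model complete. By Lemma 2.1(a), it is the model companion of $\mathrm{GVF}_e$. ∎

### 7.4 Proof of Theorem B

We use two uniqueness statements from [BDHS, §10]. Every GVF structure on $\overline{\mathbb Q}$ is a multiple of the Weil height. Every GVF structure on $\overline{k(t)}$ that is trivial on $k$ is a multiple of the usual height.

**Part 1.** The two invariants are clearly preserved by elementary equivalence. Conversely, let $K$ be e.c.

Suppose that $\operatorname{ht}(2)>0$. Then $K$ has characteristic $0$ and contains $(\overline{\mathbb Q},\kappa h)$. This subfield is e.c. by [Sz], since rescaling the height preserves existential closedness. By Theorem A it is an elementary substructure.

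Suppose that $\operatorname{ht}(2)=0$. By (2.1), the height vanishes on the algebraic closure of the prime field $k$. The values of $\operatorname{ht}$ are dense in $\mathbb R_{\ge0}$, as one sees from rational powers of an element of positive height. So an ultrapower of $K$ contains some $t$ with $\operatorname{ht}(t)=1$. It therefore contains $\overline{k(t)}$ with its usual height. This subfield is e.c. by [BH], and hence is an elementary substructure.

In both cases the theory of $K$ depends only on its characteristic and on $\operatorname{ht}(2)$.

**Part 3.** Take a nonprincipal ultraproduct of fields $(\overline{\mathbb Q},c_ih)$ with $c_i\to0^+$, or of fields $\overline{\mathbb F_{p_i}(t)}$ with $p_i\to\infty$. It is e.c. by [Sz], [BH] and Theorem A. It has characteristic $0$ and $\operatorname{ht}(2)=0$. By part 1 it is elementarily equivalent to $\overline{\mathbb C(t)}$. Łoś's theorem gives both limits.

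**Part 2.** Model completeness follows from Theorem A. As usual in continuous logic, the algorithm takes its input from a countable dense family of formulas. We start from:

* rational constants;
* the indicator functions of equations $P(x)=0$ over $\mathbb Z$;
* the heights of tuples of polynomials over $\mathbb Z$.

We close this family under sums, rational multiples, maxima, and the bounded quantifiers
$$\sup_y\ \max\big(0,\ \min(\varphi(x,y),\ a-b\operatorname{ht}(y))\big)\qquad(a,b\in\mathbb Q_{>0}).\tag{7.1}$$

Extend $T_2$ to a recursively axiomatized classical theory $T'$ as follows. For each formula $\varphi$, add a $\Gamma$-valued function symbol $f_\varphi$ and its defining axiom. For (7.1), this axiom says that the new function is the least upper bound in $\Gamma$ of the corresponding values. In the case of $\overline{\mathbb Q}$, add the axioms of characteristic $0$ and all inequalities $a<\operatorname{ht}(2)<a'$ with rational $a<\log2<a'$. In the case of $\overline{k(t)}$, add $\operatorname{ht}(2)=0$ and the axioms for the characteristic of $k$. Call the intended field $K_0$. It is a model of $T'$.

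Let $\mathfrak M$ be any model of $T'$. By induction on $\varphi$, for $x$ in $\mathfrak M^{\rm fin}$ the element $f_\varphi(x)$ is finite, and its standard part is the value of $\varphi(x)$ in $\mathfrak M^{\rm fin}$. For the step (7.1), note that elements $y$ of infinite height contribute $0$, and that the standard part of a finite least upper bound is the supremum of the standard parts.

By Proposition 7.2 and part 1, it follows that $\operatorname{st}f_\varphi=\varphi(K_0)$ for every sentence $\varphi$ and every model of $T'$.

Given $\varphi$ and a rational $\varepsilon>0$, enumerate the consequences of $T'$ until one of the form $|f_\varphi-a|<\varepsilon$, with $a\in\mathbb Q$, appears. One does appear, by Gödel's completeness theorem: any rational $a$ with $|a-\varphi(K_0)|<\varepsilon$ satisfies this inequality in all models of $T'$. Since $K_0$ is a model of $T'$, the number $a$ found in this way is within $\varepsilon$ of $\varphi(K_0)$. ∎
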